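\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Def}{Definition}[section]

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cz}{\mathcal{Z}}
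\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\vep}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\raz}{\mathbf{1}}
\newcommand{\mob}{\boldsymbol{\mu}}
\newcommand{\bfu}{\boldsymbol{u}}
\newcommand{\bfv}{\boldsymbol{v}}
\newcommand{\bfw}{\boldsymbol{w}}
\newcommand{\tfs}{T_{\va,\cs}}
\newcommand{\cut}[1]{\left\|#1\right\|_{\Box}}

\title{M\"obius disjointness for Rokhlin extensions\\ of all irrational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Tx=x+\alpha$ be any irrational rotation and let $\va\colon\T\to\R$ be continuous. We prove that $\tfs(x,y)=(Tx,S_{\va(x)}y)$ is M\"obius disjoint for every continuous flow $\cs=(S_t)$ on a compact metric space if and only if $\va$ has zero mean. The averages are ordinary ones, and the flow need not be uniquely ergodic or of zero entropy. We also prove Sarnak's conjecture for every homeomorphism of $\T^2$ of the form $(x,y)\mapsto(x+\alpha,f_x(y))$, and so for all continuous Anzai skew products. The main arithmetic step is a two-point version of Daboussi's theorem: for all multiplicative $\bfu,\bfv$ bounded by one, all $h\geq0$ and all irrational $\theta$,
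$$\lim_{N\to\infty}\frac1N\sum_{n\leq N}\bfu(n)\bfv(n+h)e^{2\pi in\theta}=0.$$
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\mob$ be the M\"obius function. A homeomorphism $S$ of a compact metric space $Y$ is {\em M\"obius disjoint} if
\beq\label{mob}
\lim_{N\to\infty}\frac1N\sum_{n\leq N}F(S^ny)\mob(n)=0
\eeq
for all $F\in C(Y)$ and $y\in Y$. Sarnak \cite{Sa} conjectured that this holds whenever $S$ has zero topological entropy.

Ku\l aga-Przymus and Lema\'nczyk \cite{KL} proposed a ``randomized'' form of~\eqref{mob}, in which the time $n$ is replaced by an ergodic sum. Let $Tx=x+\alpha$ be an irrational rotation of $\T=\R/\Z$, let $\va\colon\T\to\R$ be continuous, and put $\va^{(n)}(x)=\sum_{j=0}^{n-1}\va(T^jx)$. A continuous flow $\cs=(S_t)_{t\in\R}$ on $Y$ defines the {\em Rokhlin extension}
$$\tfs(x,y)=(Tx,S_{\va(x)}y).$$
M\"obius disjointness of $\tfs$ gives
\beq\label{ran}
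\lim_{N\to\infty}\frac1N\sum_{n\leq N}g(S_{\va^{(n)}(x)}y)\mob(n)=0
\eeq
for all $g\in C(Y)$, $x\in\T$ and $y\in Y$. The problem is to find pairs $(\alpha,\va)$ that work for all flows at once. The main theorem of \cite{KL} provides such pairs for the class of uniquely ergodic flows. There $\va\in C^{1+\delta}(\T)$ has zero mean and is not a trigonometric polynomial, and $\alpha$ belongs to a dense $G_\delta$ set depending on $\va$. The proof shows that $\tfs$ has asymptotically orthogonal powers (AOP), which yields orthogonality to all bounded multiplicative functions.

Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} later used quantitative rigidity to treat every irrational $\alpha$, for zero mean $\va\in C^{2+\vep}$ and Lipschitz flows, as well as uniquely ergodic models of the extensions. De Faveri \cite{dF} lowered the smoothness to $C^{1+\vep}$.

Even the Anzai skew products $(x,y)\mapsto(x+\alpha,y+\phi(x))$ have been understood only under regularity assumptions. For these the successive results of \cite{LS,Wa,HWY,KLR,dF} lead from analytic $\phi$ to $\phi\in C^{1+\vep}$. Chang, Wang and Zhou \cite{CWZ} handle H\"older $\phi$ of degree zero under further conditions on $\alpha$ and on the growth of the ergodic sums, and they record the H\"older case of non-zero degree as open. For merely continuous $\phi$ the logarithmically averaged form of~\eqref{mob} is known, by Frantzikinakis and Host \cite{FH1} in the uniquely ergodic case and by Huang, Tan and Xu \cite{HTX} in general.

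We remove the restrictions on $\alpha$, on the regularity of $\va$ and on the flow. Let $\cm$ be the set of multiplicative functions $\bfu\colon\N\to\C$ with $|\bfu|\leq1$. Given a homeomorphism $S$ of $Y$, we call $F\in C(Y)$ {\em strongly orthogonal} to a bounded sequence $\bfw$ if
\beq\label{strong}
\lim_{H\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\sup_{y\in Y}\Big|\frac1H\sum_{h\leq H}F(S^hy)\bfw(n+h)\Big|=0.
\eeq
This implies $\frac1N\sum_{n\leq N}F(S^ny)\bfw(n)\to0$ uniformly in $y$. It is equivalent to the strong MOMO property of \cite{AKLR} for the function $F$ (see Lemma~\ref{l:equiv}).

\vspace{1ex}

{\bf Theorem A.} {\em Let $\alpha$ be irrational and let $\va\colon\T\to\R$ be continuous. Then $\tfs$ is M\"obius disjoint for every continuous flow $\cs$ on a compact metric space if and only if $\int_\T\va=0$. In this case, for every such flow:
\begin{enumerate}[(i)]
\item each $F\in C(\T\times Y)$ is strongly orthogonal to $\mob$; in particular, \eqref{ran} holds uniformly in $x$ and $y$;
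\item if $\tfs$ is uniquely ergodic and totally ergodic, then each zero mean $F\in C(\T\times Y)$ is strongly orthogonal to every $\bfu\in\cm$.
\end{enumerate}}

\noindent This is a special case of Theorem~\ref{t:rokhlin}. There $\R$ is replaced by any locally compact second countable group, zero mean by recurrence of the cocycle, and $T$ by any minimal rotation on a connected compact Abelian group or on a connected nilmanifold. In particular, all continuous compact group extensions of these bases are M\"obius disjoint. Measurable cocycles are treated in Corollary~\ref{c:models}. The same method gives the following (see Subsection~\ref{s:circle}).

\vspace{1ex}

{\bf Theorem B.} {\em Let $\alpha$ be irrational. Every homeomorphism of $\T^2$ of the form $(x,y)\mapsto(x+\alpha,f_x(y))$ is M\"obius disjoint, and each $F\in C(\T^2)$ is strongly orthogonal to $\mob$. In particular, Sarnak's conjecture holds for $(x,y)\mapsto(x+\alpha,y+\phi(x))$ for every continuous $\phi\colon\T\to\T$, of any degree.}

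\vspace{1ex}

Both theorems rest on two arithmetic results, proved in Section~\ref{s:corr}. We write $e(t)=e^{2\pi it}$. Admissible systems are defined in Subsection~\ref{s:adm}; they include all the bases just mentioned.

\vspace{1ex}

{\bf Theorem C.} {\em Let $\bfu,\bfv\in\cm$ and $h\geq0$. Every zero mean continuous function on an admissible system is strongly orthogonal to the sequence $\bfu(n)\bfv(n+h)$. In particular, for every irrational $\theta$,}
\beq\label{dab}
\lim_{N\to\infty}\frac1N\sum_{n\leq N}\bfu(n)\bfv(n+h)e(n\theta)=0.
\eeq

{\bf Theorem D.} {\em Let $\bfu\in\cm$ and $N_l\to\infty$, and let $\sigma$ be a measure on $\T$ with
$$\int e(h\omega)\,d\sigma(\omega)=\lim_{l\to\infty}\frac1{N_l}\sum_{n\leq N_l}\bfu(n+h)\ov{\bfu(n)}\quad\text{for all }h\geq0.$$
Then $\sigma$ is the sum of an absolutely continuous measure and of atoms at rational points.}

\vspace{1ex}

For $h=0$, \eqref{dab} is Daboussi's theorem \cite{DD}. With logarithmic averages it was proved, for any number of factors, by Frantzikinakis and Host \cite{FH2}. Untwisted two-point correlations of non-pretentious functions were shown to vanish for logarithmic averages by Tao \cite{Tao}, at almost all scales by Tao and Ter\"av\"ainen \cite{TT}, and recently at all scales by OpenAI \cite{OAI}; see also \cite{Li}. The last result gives M\"obius disjointness when all invariant measures have singular spectrum. Our extensions can have a Lebesgue component in their spectrum, and we need instead to know the two-point correlations conditionally on the base. This is what Theorem~C provides. Together with Theorem~D, it shows that $\mob$ cannot correlate with a function whose orbit segments of length $H$, over a given base point, lie close to a space of dimension $o(H)$.

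The proofs of Theorems C and D use a divisibility graph. Such graphs go back to \cite{Tao}, and the use of high traces with cancellation at primes that occur only once is due to Helfgott and Radziwi\l\l\ \cite{HR} and was developed by Pilatte \cite{Pi}. The idea of padding the steps with an auxiliary divisor, and of sorting them into short multiplicative intervals so as to stay at one scale, is taken from \cite{OAI}. Long lists of auxiliary primes also appear in the work on shifted primes described in \cite{Li}. Here the padding is so heavy that the degree of the graph exceeds the logarithm of the number of its vertices. The trace can then be bounded by a short local argument (Lemma~\ref{l:graph}) which allows general phases on the edges. No theorem from these papers is used. The one deep arithmetic input beyond classical prime number theory is the estimate of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}, quoted in~\eqref{mrt}.

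Our results are qualitative, and we do not prove the AOP property. Nor do we treat cocycles of non-zero mean together with flows of zero entropy: taking $\va=1$ and suspension flows shows that this case contains Sarnak's conjecture in full.

\section{Basic notions: Furstenberg systems, admissible bases, cocycles}
\subsection{Furstenberg systems and strong orthogonality}
Let $\Omega=\{z\in\C:|z|\leq1\}^{\Z}$, with the shift $\tau$ and the coordinate functions $\pi_h$. A sequence $\bfw\colon\N\to\C$ with $|\bfw|\leq1$, extended by zero, is a point of $\Omega$. A {\em Furstenberg system} of $\bfw$ is a weak limit $\kappa$ of $\frac1{N_l}\sum_{n\leq N_l}\delta_{\tau^n\bfw}$ with $N_l\to\infty$.

For a function $f$ on a measure-preserving system $(Y,\nu,S)$, the spectral measure $\sigma_f$ is given by $\int e(h\omega)\,d\sigma_f(\omega)=\int f\circ S^h\cdot\ov f\,d\nu$. We write $\ci$ for the $\sigma$-algebra of invariant sets. The next lemma is essentially known (cf.\ \cite{AKLR,KKLR}).

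\begin{Lemma}\label{l:equiv}
Let $S$ be a homeomorphism of a compact metric space $Y$, let $F\in C(Y)$ and $|\bfw|\leq1$. The following are equivalent.
\begin{enumerate}[(a)]
\item $F$ is strongly orthogonal to $\bfw$.
\item For all $1\leq b_1<b_2<\ldots$ with $b_{k+1}-b_k\to\infty$ and all $(y_k)\subset Y$,
$$\frac1{b_{K+1}}\sum_{k\leq K}\Big|\sum_{b_k\leq n<b_{k+1}}F(S^ny_k)\bfw(n)\Big|\to0\quad\text{as }K\to\infty.$$
\item $\E_\rho(\pi_0\ot F\mid\ci)=0$ for every $\tau\times S$-invariant probability measure $\rho$ whose first marginal is a Furstenberg system of $\bfw$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Put $A_H(z,y)=|\frac1H\sum_{h\leq H}\pi_h(z)F(S^hy)|$. By the mean ergodic theorem, (c) says that $\int A_H\,d\rho\to0$. Since $\sup_yA_H(\cdot,y)$ is continuous on $\Omega$, (a) implies (c).

Assume (c). Take a subsequence of $K$ along which the expression in (b) tends to some $\delta$ and
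$$\frac1{b_{K+1}}\sum_{k\leq K}\sum_{b_k\leq n<b_{k+1}}\delta_{(\tau^n\bfw,S^ny_k)}\to\rho.$$
As $K=o(b_{K+1})$, the measure $\rho$ is as in (c). Shifting a block by $h\leq H$ changes its sum by $O(H)$. Hence $\delta\leq\int A_H\,d\rho$ for every $H$, and (b) follows.

Suppose that (a) fails. Then there are $\delta>0$, $H_i\to\infty$ and $N_i$ with $N_{i-1}+H_i=o(N_i)$ such that the average in~\eqref{strong} exceeds $\delta$ for $(H,N)=(H_i,N_i)$. For some residue class $C_i$ modulo $H_i$,
$$\sum_{n\leq N_i,\ n\in C_i}\sup_y\Big|\sum_{h\leq H_i}F(S^hy)\bfw(n+h)\Big|>\delta N_i.$$
Let $(b_k)$ list the numbers $n+1$ with $n\in C_i$, $N_{i-1}+H_i<n\leq N_i$, $i\geq2$. For $b_k=n+1$ put $y_k=S^{-n}y$, where $y$ attains the supremum. When $b_{K+1}$ is the last number of the $i$th group, the expression in (b) is at least $\delta-o(1)$. So (b) fails.
\end{proof}

For fixed $\bfw$, the functions satisfying (a) form a closed subspace of $C(Y)$.

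\subsection{Admissible bases}\label{s:adm}
Call a tuple $(r_1,\ldots,r_l)$ of positive integers {\em separated} if some prime divides all its entries except exactly one. Reducing modulo this prime, we see that
\beq\label{sep}
\pm r_1^s\pm\ldots\pm r_l^s\neq0\quad\text{for all $s\geq1$ and all signs.}
\eeq

\begin{Def}
A bounded sequence $a$ has {\em orthogonal dilates} if
$$\lim_{R\to\infty}\frac1R\sum_{t\leq R}\prod_{i=1}^la_i(r_it+s_i)=0$$
for all separated $(r_1,\ldots,r_l)$, all integers $s_i\geq0$ and all $a_i\in\{a,\ov a\}$.

Let $T$ be a homeomorphism of a compact metric space $X$. A function $F\in C(X)$ has {\em orthogonal dilates} if $\int F_1\ot\ldots\ot F_l\,d\rho=0$ for all separated $(r_1,\ldots,r_l)$, all $F_i\in\{F,\ov F\}$ and all $T^{r_1}\times\ldots\times T^{r_l}$-invariant probability measures $\rho$.

A uniquely ergodic system $(X,\mu,T)$ is {\em admissible} if the functions with orthogonal dilates span a dense subspace of $\{F\in C(X):\int F\,d\mu=0\}$.
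\end{Def}

\begin{Lemma}\label{l:adm}
Minimal rotations on connected compact metrizable Abelian groups and minimal nilrotations on connected nilmanifolds are admissible.
\end{Lemma}
\begin{proof}
Let $Tx=x+\alpha$ and let $F$ be a non-trivial character. By connectedness and minimality, $F(\alpha)$ is not a root of unity. So $F_1\ot\ldots\ot F_l$ is an eigenfunction of $T^{r_1}\times\ldots\times T^{r_l}$ whose eigenvalue is different from $1$, by~\eqref{sep}. This proves the first claim, which is all that Theorems A and B need.

For nilrotations we use a standard commutator argument and the basic facts from \cite{Le} and \cite[Chapters 10--11]{HK}. Let $X=G/\Gamma$ be $s$-step, $s\geq2$, and $Tx=ax$. We may assume that $G$ is generated by $a$ and the identity component. Then the terms $G_i$, $i\geq2$, of the lower central series are connected, and $Z=G/G_2\Gamma$ is a torus. Expand along the action of the torus $G_s/(G_s\cap\Gamma)$ and use induction on $s$. It remains to treat $F$ with $F(cx)=\chi(c)F(x)$ for $c\in G_s$, where $\chi$ is a non-trivial character.

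We may assume that $\rho$ is ergodic for $\widetilde a=(a^{r_1},\ldots,a^{r_l})$. Then its stabilizer $E\subset G^l$ is a closed subgroup which contains $\widetilde a$ and acts transitively on the support of $\rho$, and this support is an orbit closure. Hence $E$ maps onto the subtorus $\{(r_1z,\ldots,r_lz):z\in Z\}$ of $Z^l$, and the same holds for the Lie algebras. So for $g=a$, and for every $g$ in the image of the exponential map, $E$ contains an element congruent to $(g^{r_1},\ldots,g^{r_l})$ modulo $G_2^l$. Such elements $g$ generate $G$. The $s$-fold commutator is a homomorphism in each variable and factors through $G/G_2$. Therefore $E$ contains $(c^{r_1^s},\ldots,c^{r_l^s})$ for every $c\in G_s$. This element multiplies $F_1\ot\ldots\ot F_l$ by $\chi(c)^{\pm r_1^s\pm\ldots\pm r_l^s}$. By~\eqref{sep} and the connectedness of $G_s$, this factor differs from $1$ for some $c$. So the integral vanishes.
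\end{proof}

\subsection{Recurrent cocycles}
Let $(X,\mu,T)$ be ergodic, let $G$ be a locally compact second countable (lcsc) group, and let $\va\colon X\to G$ be Borel. Put $\va^{(n)}(x)=\va(T^{n-1}x)\cdots\va(x)$. Following \cite{Sch}, $\va$ is {\em recurrent} if for every set $C$ of positive measure and every neighbourhood $U$ of the identity there is $n\geq1$ with
$$\mu(C\cap T^{-n}C\cap[\va^{(n)}\in U])>0.$$
Every cocycle with values in a compact group is recurrent, by Poincar\'e's theorem. By Atkinson's theorem \cite{At}, an integrable $\va\colon X\to\R$ is recurrent if and only if $\int\va\,d\mu=0$.

If $\va$ is recurrent then, for every $U$ and $J$,
\beq\label{returns}
\#\{n\geq1:\va^{(n)}(x)\in U\}\geq J\quad\text{for a.e. }x.
\eeq
Indeed, choose a neighbourhood $V$ with $V^J\subset U$. The set of points $x$ with $\va^{(n)}(x)\notin V$ for all $n\geq1$ is null, since otherwise it could serve as $C$. Now concatenate $J$ returns to $V$.

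\section{Random matrices on coloured graphs}
For a matrix $\xi$ indexed by $V_1\times V_2$ we put
$$\cut{\xi}=\max_{|f|,|g|\leq1}\Big|\sum_{v\in V_1,\,v'\in V_2}\xi_{vv'}f(v)g(v')\Big|.$$
Consider a finite simple bipartite graph on $V=V_1\sqcup V_2$ with coloured edges. A vertex {\em sees} a colour if it lies on an edge of that colour. Let $\xi=(\xi_e)$ be random variables indexed by the edges, with $|\xi_e|\leq1$. We regard $\xi$ as a matrix that vanishes off the edges. We call $\xi$ {\em colour-orthogonal} if $\E(\zeta_1\cdots\zeta_l)=0$ whenever $\zeta_i\in\{\xi_{e_i},\ov{\xi_{e_i}}\}$ and some colour occurs exactly once in the list $e_1,\ldots,e_l$.

\begin{Lemma}\label{l:graph}
Let $m\geq\log|V|$ be a positive integer, $\vep>0$ and $w\colon V\to(0,\infty)$. Assume that, for each vertex $v$:
\begin{enumerate}
\item[(G1)] $\deg v\leq w(v)$ and $m\leq\vep w(v)$;
\item[(G2)] at most $\vep w(v)$ edges at $v$ have any given colour;
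\item[(G3)] for each colour $c$ there is at most one edge $vv'$, of colour different from $c$, such that $v'$ sees $c$.
\end{enumerate}
Then $\E\cut{\xi}\leq5\sqrt\vep\sum_{v\in V}w(v)$ for every colour-orthogonal $\xi$.
\end{Lemma}

The auxiliary graph in the proof is a relative of the Kikuchi graphs of \cite{WEM}.

\begin{proof}
Let $A$ be the Hermitian matrix on $V$ with $A_{vv'}=\xi_{vv'}(w(v)w(v'))^{-1/2}$ for $v\in V_1$, $v'\in V_2$, and with zero entries inside each part. Then
\beq\label{cutop}
\cut{\xi}\leq\|A\|\Big(\sum_{V_1}w\Big)^{1/2}\Big(\sum_{V_2}w\Big)^{1/2}\leq\frac12\|A\|\sum_Vw.
\eeq
By colour-orthogonality,
\beq\label{trace}
\E\|A\|^{2m}\leq\E\,{\rm tr}\,A^{2m}\leq\sum\prod_{t=1}^{2m}\frac1{w(v_t)},
\eeq
where the sum runs over the closed walks $v_0,\ldots,v_{2m}=v_0$ on which no colour occurs exactly once.

Form a new graph whose vertices are the pairs $(v,I)$, with $v\in V$ and $I$ a set of at most $m$ colours. Join $(v,I)$ to $(v',I')$ if $vv'$ is an edge and its colour $c$ satisfies
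$$c\in I\cup I',\qquad I\setminus\{c\}=I'\setminus\{c\}.$$
An edge at $v$ has at most two lifts at $(v,I)$, so $\deg(v,I)\leq2w(v)$. Let $\widetilde A$ be the adjacency matrix of the new graph, with weights $(w(v)w(v'))^{-1/2}$.

Take a walk from~\eqref{trace}, with colours $c_1,\ldots,c_{2m}$, and put
$$I_t=\{c_1,\ldots,c_t\}\cap\{c_{t+1},\ldots,c_{2m}\}.$$
Then $|I_t|\leq m$, and $I_{t-1}$ and $I_t$ can differ only in $c_t$. As $c_t$ occurs again either earlier or later, $c_t\in I_{t-1}\cup I_t$. So $(v_t,I_t)$ is a closed walk based at $(v_0,\emptyset)$, and therefore
\beq\label{lift}
\E\|A\|^{2m}\leq|V|\,\|\widetilde A\|^{2m}.
\eeq

To bound $\|\widetilde A\|$, we assign each new edge to one of its ends, called its owner. Label the ends $(v,I)$ and $(v',I')$ so that the colour $c$ lies in $I$. If $v$ sees no other colour from $I$, the owner is $(v,I)$. Otherwise the owner is $(v',I')$; in this case $v$ sees a colour from $I'\setminus\{c\}$.

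Now fix any vertex $(v,I)$. The edges it owns by the first rule all have the same colour, so there are at most $2\vep w(v)$ of them by (G2). An edge it owns by the second rule is a lift of an edge $vv'$ such that $v'$ sees some $c'\in I$ other than the colour of $vv'$. By (G3) and (G1) there are at most $2|I|\leq2\vep w(v)$ of these. So $(v,I)$ owns at most $4\vep w(v)$ edges.

Write $o$ for the owner of an edge and $o'$ for its other end, and put $w(v,I)=w(v)$. For every vector $\phi$, the Cauchy--Schwarz inequality gives
$$|\langle\widetilde A\phi,\phi\rangle|\leq2\Big(\sum_{\text{edges}}\frac{|\phi(o)|^2}{w(o)}\Big)^{1/2}\Big(\sum_{\text{edges}}\frac{|\phi(o')|^2}{w(o')}\Big)^{1/2}\leq2\sqrt{4\vep}\,\sqrt2\,\|\phi\|^2.$$
Since $|V|^{1/(2m)}\leq\sqrt e$, \eqref{lift} yields $\E\|A\|\leq10\sqrt\vep$. The result follows from~\eqref{cutop}.
\end{proof}

\section{The divisor graph}\label{s:div}
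\subsection{The steps and the norm estimate}
Fix $h\geq1$ and let $B$ be a large integer. In this section $o(1)$ refers to $B\to\infty$. Let $\cp$ and $\cq$ be the sets of primes in
$$(e^B,e^{B^2}]\quad\text{and}\quad(e^{B^3},e^{B^4}],$$
respectively, and let $M$ be the product of all these primes. Both $L:=\sum_{p\in\cp}1/p$ and $\sum_{q\in\cq}1/q$ equal $\log B+o(1)$.

Put $k=B^{14}$. Let $\cd$ be the set of integers $d=pr$, where $p\in\cp$ and $r$ is a product of $k$ distinct primes from $\cq$. We call $p$ the {\em colour} of $d$ and $j(d)=\lfloor B\log d\rfloor$ its {\em level}. Since $\log d\leq B^{18}+B^2$, there are $O(B^{19})$ levels. Put
$$\cd_j=\{d\in\cd:j(d)=j\},\quad W_j=\sum_{d\in\cd_j}\frac1d,\quad W=\sum_jW_j,\quad H=h\max\cd.$$

For a level $j$ and $0\leq b<M$, let $\Gamma_{j,b}$ be the bipartite graph with left vertices $1,\ldots,H$ and right vertices $1,\ldots,2H$, defined as follows. For each $d\in\cd_j$ dividing $b+i$, the left vertex $i$ is joined to the right vertex $i+hd$, and this edge gets the colour of $d$.

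\begin{Prop}\label{p:norm}
There are $\delta_B\to0$ such that, for all colour-orthogonal families $\xi^{j,b}$ on the graphs $\Gamma_{j,b}$,
$$\sum_j\frac1M\sum_{b=0}^{M-1}\E\cut{\xi^{j,b}}\leq\delta_BHW.$$
\end{Prop}

\subsection{Typical edges}
Let $\ce=\{(n,d)\in\Z/M\Z\times\cd:d\mid n\}$, so that $|\ce|=MW$. Let $\Delta_j(n)$ be the number of $d\in\cd_j$ dividing $n$, and let $\Delta_j(n,p)$ count those of colour $p$. Put $\vep=(\log B)^{-1/2}$. A pair $(n,d)\in\ce$, with $d$ of colour $p$ and level $j$, is {\em typical} if:
\begin{enumerate}
\item[(T1)] $\Delta_j(n)\geq B^{20}$;
\item[(T2)] $\Delta_j(n,p)\leq\vep\Delta_j(n)$;
\item[(T3)] whenever $d_1\neq d_2$ in $\cd$ divide $n$, and $p'\in\cp$ does not divide $n$, the prime $p'$ divides neither both of $n+hd_1$, $n+hd_2$ nor both of $n-hd_1$, $n-hd_2$.
\end{enumerate}

\begin{Lemma}\label{l:typ}
All but $o(|\ce|)$ pairs in $\ce$ are typical.
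\end{Lemma}
\begin{proof}
Choose $(n,d)\in\ce$ uniformly and write $d=pr$. Then $d$ has probability $1/(dW)$, and given $d$, the residues of $n$ modulo the prime factors of $M/d$ are independent and uniform. Given $n$, the number $d$ is uniform among the divisors of $n$ in $\cd$. Let $P(n)$ and $Q(n)$ be the sets of primes in $\cp$ and $\cq$ dividing $n$, and write $|Q(n)|=k+k'$.

Let $\lambda$ be the probability measure $dt/(t\log B)$ on $[B^3,B^4]$. Call $n$ {\em regular} if $k'$ and $|P(n)|$ lie in $[\frac12\log B,2\log B]$ and
\beq\label{reg}
\Big|\frac{\#\{q\in Q':\log q\in I\}}{k+1}-\lambda(I)\Big|\leq2B^{-6}
\eeq
for all intervals $I$ and all $Q'\subset Q(n)$ with $|Q'|=k+1$.

We first check that $n$ is regular with probability $1-o(1)$. Given $d$, each of $k'$ and $|P(n)|-1$ is a sum of independent Bernoulli variables with total mean $\log B+o(1)$, so Chebyshev's inequality gives the first condition. The prime factors of $r$ are distributed as $k$ independent primes $q\in\cq$, chosen with probability proportional to $1/q$ and conditioned to be distinct. The conditioning event has probability $1-O(k^2e^{-B^3})$. By the prime number theorem, the distribution function of $\log q$ differs from that of $\lambda$ by $O(B^{-9})$. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Ma}, the empirical distribution function of $k$ independent samples is uniformly within $t$ of the true one, except with probability $2e^{-2kt^2}$. Take $t=B^{-6}/4$. Since $Q'$ differs from the set of prime factors of $r$ in at most $2k'$ elements, \eqref{reg} follows.

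Regularity depends only on $P(n)$ and $Q(n)$. For regular $n$, the number $D=|P(n)|\binom{k+k'}{k'}$ of divisors of $n$ in $\cd$ satisfies
$$B^{(\log B)/2}\leq(k/k')^{k'}\leq D\leq e^{O(\log^2B)}.$$

{\em Condition (T1).} Fix a regular $n$. The levels with $\Delta_j(n)<B^{20}$ contain $O(B^{39})=o(D)$ of its divisors in $\cd$.

{\em Condition (T2).} Fix a regular $n$. We can sample $d$ by choosing $p\in P(n)$ uniformly, then independently a uniform set $Q'\subset Q(n)$ of size $k+1$, and finally deleting a uniform element $q$ from $Q'$. Fix $Q'$, put $t_0=\sum_{q'\in Q'}\log q'$, and let $I_j=\{t:j\leq B(t_0-t)<j+1\}$. Then $j(d)=j$ exactly when $\log q\in I_j+\log p$. Only $O(B^5)$ of these intervals meet $[B^3,B^4]$. So~\eqref{reg} gives
$$\sum_j\big|\mathbb P(j(d)=j\mid n,Q',p)-\lambda(I_j+\log p)\big|=O(1/B).$$
The density of $\lambda$ has total variation $O(B^{-3})$ and $\log p\leq B^2$. Hence we may replace $\lambda(I_j+\log p)$ by $\lambda(I_j)$, which does not depend on $p$.

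Put $R(p,j)=\Delta_j(n,p)/\Delta_j(n)$, with $0/0=0$. As $\sum_pR(p,j)\leq1$ for every $j$, we obtain
\begin{align*}
\E\big(R(p,j(d))\mid n,Q'\big)&=\frac1{|P(n)|}\sum_j\lambda(I_j)\sum_{p'\in P(n)}R(p',j)+O(1/B)\\
&=O(1/\log B).
\end{align*}
By Markov's inequality, (T2) fails with probability $O(\vep)$.

{\em Condition (T3).} Condition on $P(n)$ and $Q(n)$, with $n$ regular. For $p'\in\cp\setminus P(n)$, the residue of $n$ modulo $p'$ is uniform among the non-zero classes. If $p'$ violates (T3) for $d_1,d_2$, then $p'\mid d_1-d_2$, because $p'>h$. This leaves $O(B^{18})$ primes for each pair, and each violates (T3) with probability $O(e^{-B})$. The total probability is $O(D^2B^{18}e^{-B})=o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:norm}}
In $\Gamma_{j,b}$, delete the edge from $i$ to $i+hd$ unless both $(b+i,d)$ and $(b+i+hd,d)$ are typical. The map $(n,d)\mapsto(n+hd,d)$ permutes $\ce$. So by Lemma~\ref{l:typ} the number of deleted edges, averaged over $b$ and summed over $j$, is $o(HW)$. Each deletion changes $\cut{\xi^{j,b}}$ by at most one.

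Discard the isolated vertices, and apply Lemma~\ref{l:graph} to what remains (if anything), with $m=2B^{18}\geq\log(3H)$ and $w(v)=\Delta_j(b+v)$. Every edge at $v$, on either side, comes from a different $d\in\cd_j$ dividing $b+v$. Thus (G1) and (G2) follow from (T1) and (T2).

To check (G3), let $v$ be a left vertex and $n=b+v$. Suppose that two edges at $v$, given by $d_1\neq d_2$, have colours different from $p'$ and lead to vertices that see $p'$. Then $p'$ divides $n+hd_1$ and $n+hd_2$. Since $p'\nmid hd_1$, we have $p'\nmid n$, contradicting (T3). For a right vertex the argument is the same, with minus signs.

Finally, the average of $\sum_vw(v)$ over $b$ is at most $3HW_j$. So the remaining edges contribute at most $15\sqrt\vep HW$. \qed

\section{Two-point correlations of multiplicative functions}\label{s:corr}
We keep the notation of Section~\ref{s:div}. Throughout, $N\to\infty$ first, with $B$ fixed, and then $B\to\infty$. Let $\bfu,\bfv\in\cm$, and put
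$$c_h(x)=\frac1x\sum_{n\leq x}\bfu(n)\bfv(n+h).$$

\begin{Prop}\label{p:twist}
If $|a|\leq1$ has orthogonal dilates, then for every $h\geq0$,
$$\lim_{N\to\infty}\frac1N\sum_{n\leq N}a(n)\bfu(n)\bfv(n+h)=0.$$
\end{Prop}

\begin{Prop}\label{p:ident}
For every $h\geq0$,
$$\lim_{B\to\infty}\limsup_{N\to\infty}\Big|c_h(N)-\frac1L\sum_{p\in\cp}\frac{\ov{\bfu(p)\bfv(p)}}p\,c_{ph}(pN)\Big|=0.$$
\end{Prop}

The second statement is an analogue, valid at every scale, of identities from \cite{Tao,TT}. Combined with \cite{MRT} as in \cite{Tao}, it also leads to the qualitative two-point Chowla conjecture, which is the theorem of \cite{OAI}. We do not need this consequence.

\subsection{Dilating a correlation}
In both propositions, the case $h=0$ follows from the case $h=1$ for the pair $(\bfu\bfv,1)$. So let $h\geq1$.

Suppose that $\sum_p(1-|\bfu(p)|)/p=\infty$. The function $|\bfu(n)|$ is bounded by the periodic function $\prod_{p\leq y,\,p\|n}|\bfu(p)|$, whose mean tends to zero as $y\to\infty$. So $|\bfu|$ has mean zero and both propositions are trivial. The same applies to $\bfv$. We therefore assume that both series converge.

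For $p\mid M$ write $\bfu(p)=z_p|\bfu(p)|$ with $|z_p|=1$. Let $\bfu_B\in\cm$ be equal to $z_p^i$ at $p^i$ for $p\mid M$, and to $\bfu$ at all other prime powers. Then
$$\frac1x\sum_{n\leq x}|\bfu(n)-\bfu_B(n)|\leq\sum_{p>e^B}\Big(\frac{1-|\bfu(p)|}p+\frac2{p^2}\Big),$$
which tends to zero as $B\to\infty$. Define $\bfv_B$ in the same way. Replacing $\bfu,\bfv$ by $\bfu_B,\bfv_B$, also in the coefficients in Proposition~\ref{p:ident}, causes an error that vanishes in our order of limits. So, for fixed $B$, we may assume that
$$\gamma_d\,\bfu(dn)\bfv(dn')=\bfu(n)\bfv(n')\quad\text{for all $n,n'$ and all $d\mid M$},$$
where $\gamma_d=\ov{\bfu(d)\bfv(d)}$ has modulus one.

Put $N_j=e^{j/B}N$ and, for a sequence $|a|\leq1$,
$$\Sigma_j(a)=\frac1{N_j}\sum_{n\leq N_j}\ \sum_{d\in\cd_j,\ d\mid n}\gamma_d\,a(n/d)\,\bfu(n)\bfv(n+hd).$$
For $d\in\cd_j$ we have $e^{-1/B}N<N_j/d\leq N$. Substituting $dn$ for $n$, we obtain, for large $N$,
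\beq\label{dil}
\frac1W\sum_j\Sigma_j(a)=\frac1N\sum_{n\leq N}a(n)\bfu(n)\bfv(n+h)+O(1/B).
\eeq
On the other hand, averaging over translates gives
\begin{multline}\label{window}
\Sigma_j(a)=\frac1{HN_j}\sum_{n\leq N_j}\sum_{i\leq H}\ \sum_{d\in\cd_j,\ d\mid n+i}\gamma_d\,a\Big(\frac{n+i}d\Big)\bfu(n+i)\bfv(n+i+hd)\\+O_B(1/N).
\end{multline}

\subsection{Proof of Theorem C}
\begin{proof}[Proof of Proposition~\ref{p:twist}]
In~\eqref{window} write $n=Mt+b$ with $0\leq b<M$. The sum over $i$ and $d$ runs over the edges of $\Gamma_{j,b}$. Its modulus is at most $\cut{\xi^{j,b}(t)}$, where the entry of $\xi^{j,b}(t)$ on the edge from $i$ to $i+hd$ is
$$\gamma_d\,a\Big(\frac Md\,t+\frac{b+i}d\Big).$$
Choose $t$ uniformly in $[1,N_j/M]$. Any sequence of values $N\to\infty$ has a subsequence along which these finitely many random matrices converge in distribution.

If a colour $p$ occurs exactly once among $d_1,\ldots,d_l$, then $p$ divides all but exactly one of the numbers $M/d_1,\ldots,M/d_l$. Since $a$ has orthogonal dilates, the limit families are colour-orthogonal. Proposition~\ref{p:norm} now gives
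$$\limsup_{N\to\infty}\frac1W\sum_j|\Sigma_j(a)|\leq\delta_B.$$
Use~\eqref{dil} and let $B\to\infty$.
\end{proof}

To prove Theorem C, it suffices to consider $F\in C(X)$ with orthogonal dilates and $|F|\leq1$. We check condition (b) of Lemma~\ref{l:equiv}. Given $(b_k)$ and $(x_k)\subset X$, put $a(n)=z_kF(T^nx_k)$ for $b_k\leq n<b_{k+1}$, and $a(n)=0$ for $n<b_1$. Choose $|z_k|=1$ so that the sum of $a(n)\bfu(n)\bfv(n+h)$ over each block is non-negative.

Let $(r_1,\ldots,r_l)$ be separated. The function $F_1\ot\ldots\ot F_l$ has zero integral for every invariant measure of $T^{r_1}\times\ldots\times T^{r_l}$, so its ergodic averages tend to zero uniformly on $X^l$. The range $t\leq R$ splits into $o(R)$ intervals, on each of which every $r_it+s_i$ stays in one block. Hence $a$ has orthogonal dilates, and Proposition~\ref{p:twist} gives (b). Formula~\eqref{dab} is the case of the rotation by $\theta$. \qed

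\subsection{Proof of Proposition~\ref{p:ident}}
Take $a=1$. Let $\Sigma_j'$ be obtained from $\Sigma_j(1)$ by replacing $\raz_{pr\mid n}$ with $p^{-1}\raz_{r\mid n}$, for each $d=pr\in\cd_j$. Substituting $rn$ for $n$ gives
$$\Sigma'_j=\sum_{pr\in\cd_j}\frac{\gamma_p}{pr}\,c_{ph}(N_j/r).$$
Here $e^{-1/B}pN<N_j/r\leq pN$, and $W=L\sum_r1/r$. Therefore
\beq\label{model}
\frac1W\sum_j\Sigma'_j=\frac1L\sum_{p\in\cp}\frac{\gamma_p}p\,c_{ph}(pN)+O(1/B).
\eeq

Fix $j$. Let $A_p(b)$ and $A'_p(b)$ be the $H\times2H$ matrices whose entries at $(i,i+hpr)$, for $pr\in\cd_j$, are
$$\gamma_{pr}\raz_{pr\mid b+i}\quad\text{and}\quad\gamma_{pr}\,p^{-1}\raz_{r\mid b+i},$$
respectively, with all other entries zero. By~\eqref{window} and its analogue for $\Sigma_j'$,
$$|\Sigma_j(1)-\Sigma'_j|\leq\frac1H\,\E_b\cut{\sum_{p\in\cp}(A_p(b)-A'_p(b))}+O_B(1/N),$$
where $b$ is uniform modulo $M$.

Condition on the residues of $b$ modulo the primes in $\cq$. The matrices $A_p(b)$, $p\in\cp$, are then independent, with means $A'_p(b)$. Let $\eta_p$ be independent random signs. Comparison with an independent copy gives the usual symmetrization inequality
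$$\E_b\cut{\sum_p(A_p(b)-A'_p(b))}\leq2\,\E_b\,\E_\eta\cut{\sum_p\eta_pA_p(b)}.$$
For fixed $b$, the matrix $\sum_p\eta_pA_p(b)$ is a colour-orthogonal family on $\Gamma_{j,b}$. So Proposition~\ref{p:norm} yields
$$\limsup_{N\to\infty}\frac1W\sum_j|\Sigma_j(1)-\Sigma'_j|\leq2\delta_B.$$
Together with~\eqref{dil} and~\eqref{model}, this proves the proposition. \qed

\subsection{Proof of Theorem D}
Pass to a subsequence such that, for each $x\in\N$, the function $\bfu$ generates a Furstenberg system along $(xN_l)$. Let $\sigma_x$ be the spectral measure of $\pi_0$ in this system. It has mass at most one, and $\sigma_1=\sigma$. For a trigonometric polynomial $P(\omega)=\sum_hP_he(h\omega)$,
$$x\int|P|^2\,d\sigma_x=\lim_{l\to\infty}\frac1{N_l}\sum_{n\leq xN_l}\Big|\sum_hP_h\bfu(n+h)\Big|^2.$$
Every non-negative continuous function is a uniform limit of functions $|P|^2$. So $x\sigma_x$ increases with $x$, and in particular $\sigma_p\leq2\sigma_{2s}$ for $s<p\leq2s$.

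Apply Proposition~\ref{p:ident} to the pair $(\ov\bfu,\bfu)$. It gives
\beq\label{push}
\int\psi\,d\sigma=\lim_{B\to\infty}\frac1L\sum_{p\in\cp}\frac{|\bfu(p)|^2}p\int\psi(p\omega)\,d\sigma_p(\omega)
\eeq
for $\psi(\omega)=e(h\omega)$, $h\geq0$. By conjugation and density, \eqref{push} holds for all $\psi\in C(\T)$.

Let $\theta_{s,\omega}$ be the distribution of $p\omega$, where $p$ is uniform among the primes in $(s,2s]$. Let $\ck$ be the compact set of all weak limits of $\theta_{s_i,\omega_i}$ with $s_i\to\infty$. For $\psi\geq0$, Chebyshev's bound gives
$$\sum_{s<p\leq2s}\frac1p\int\psi(p\omega)\,d\sigma_p(\omega)\ll\frac1{\log s}\sup_\omega\int\psi\,d\theta_{s,\omega}.$$
The sum of $1/\log s$ over the powers of two in $[e^B/2,e^{B^2}]$ is $O(L)$. So~\eqref{push} implies
\beq\label{dom}
\int\psi\,d\sigma\ll\max_{\theta\in\ck}\int\psi\,d\theta\qquad(\psi\in C(\T),\ \psi\geq0),
\eeq
with an absolute constant.

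We use the following standard consequence of Vinogradov's minor arc bound and the Siegel--Walfisz theorem (see \cite[Chapter 3]{Va}). For each $\delta>0$ there is $C$ such that, if $s$ is large and $|\int e(t)\,d\theta_{s,\omega}(t)|\geq\delta$, then $r\omega$ is within $C/s$ of an integer for some $1\leq r\leq C$.

Let $\theta=\lim\theta_{s_i,\omega_i}$. If $\theta$ is not Lebesgue measure, it has a non-zero Fourier coefficient at some $h\geq1$. Apply the above to $h\omega_i$. Along a subsequence we get $\omega_i=a/r+\beta_i/s_i$, with $a/r$ fixed and $\beta_i\to\beta\in\R$. By the prime number theorem in arithmetic progressions, $\theta$ is the distribution of $ab/r+\beta t$, where $b\in(\Z/r\Z)^\times$ and $t\in[1,2]$ are independent and uniform. Thus each $\theta\in\ck$ is either absolutely continuous or supported on rational points.

Let $A\subset\T$ be a compact Lebesgue null set without rational points, and take continuous $\psi_i$ decreasing to $\raz_A$. Then $\int\psi_i\,d\theta$ decreases to zero for each $\theta\in\ck$, and the convergence is uniform by Dini's theorem. So $\sigma(A)=0$ by~\eqref{dom}. Inner regularity completes the proof. \qed

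\section{Lifting orthogonality to extensions of sublinear rank}
\subsection{The criterion}
Let $(Y,\nu,S)$ be a measure-preserving automorphism with a factor map $y\mapsto x(y)$ onto $(X,\mu,T)$. For $F\in L^2(\nu)$ put $\vec F_H(y)=(F(S^hy))_{h=1}^H\in\C^H$. The norm on $\C^H$ is the Euclidean one.

\begin{Def}
The function $F$ has {\em sublinear rank} over $X$ if for each $\vep>0$ there are $H\geq1$ and a measurable family $(P_x)_{x\in X}$ of orthogonal projections of $\C^H$ such that
$$\int{\rm rank}\,P_x\,d\mu\leq\vep H,\qquad\int\|\vec F_H(y)-P_{x(y)}\vec F_H(y)\|^2\,d\nu\leq\vep H.$$
The extension has {\em sublinear rank} if such functions span a dense subspace of $L^2(\nu)$.
\end{Def}

This is a relative, linear-algebraic counterpart of the measure complexity used in \cite{HWY}.

\begin{Th}\label{t:crit}
Let $S$ be a homeomorphism of a compact metric space $Y$. Assume that for each invariant probability measure $\nu$, the system $(Y,\nu,S)$ is an extension of sublinear rank of an admissible system. Let $F\in C(Y)$.
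\begin{enumerate}[(i)]
\item $F$ is strongly orthogonal to $\mob$.
\item If, for each invariant $\nu$, the spectral measure of $F$ has no rational atoms, then $F$ is strongly orthogonal to every $\bfu\in\cm$.
\end{enumerate}
\end{Th}

For (i) we need the theorem of Matom\"aki, Radziwi\l\l\ and Tao \cite[Theorem 1.7]{MRT}, in the following form: for every $\theta\in\R$,
\beq\label{mrt}
\lim_{H\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\Big|\frac1H\sum_{h\leq H}\mob(n+h)e(h\theta)\Big|=0.
\eeq
It implies that $\sigma_{\pi_0}$ has no atoms in any Furstenberg system of $\mob$.

\subsection{Proof of Theorem~\ref{t:crit}}
Let $\bfu\in\cm$. We check condition (c) of Lemma~\ref{l:equiv}. Let $\rho$ be an invariant measure on $\Omega\times Y$ whose marginals are a Furstenberg system $\kappa$ of $\bfu$ and a measure $\nu$. Let $(X,\mu,T)$ be the corresponding admissible factor. Denote by $\cz$ the closed linear span of the $\pi_h$ in $L^2(\kappa)$.

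{\em Step 1.} We claim that
\beq\label{cov}
\E_\rho(\phi\,\ov{\phi'}\mid X)=\int\phi\,\ov{\phi'}\,d\kappa\qquad(\phi,\phi'\in\cz).
\eeq
Fix $h\geq0$. The map $(z,y)\mapsto((\ov{z_n}z_{n+h})_{n\in\Z},x(y))$ sends $\rho$ to an invariant measure on $\Omega\times X$. Its first marginal is a Furstenberg system of the sequence $\ov{\bfu(n)}\bfu(n+h)$. By Theorem C and Lemma~\ref{l:equiv}, $\ov{\pi_0}\pi_h$ is orthogonal to every zero mean function from $C(X)$. So $\E_\rho(\ov{\pi_0}\pi_h\mid X)$ is constant. Invariance and conjugation give~\eqref{cov} for all pairs $\pi_i,\pi_j$, and the claim follows by linearity and continuity.

{\em Step 2.} Let $\phi\in\cz$ have an absolutely continuous spectral measure. We claim that
\beq\label{ac}
\E_\rho(\phi\ot F'\mid\ci)=0\quad\text{for all }F'\in L^2(\nu).
\eeq
The left side is bilinear and continuous from $L^2\times L^2$ to $L^1$. So we may assume that $F'$ has sublinear rank and, by the spectral theorem, that the density of $\sigma_\phi$ is bounded by some $K$.

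Given $\vep$, take $H$ and $(P_x)$ as in the definition, and put $\Phi=(\ov{\phi\circ\tau^h})_{h=1}^H$. The matrix $C=\int\Phi\Phi^*\,d\kappa$ satisfies $0\leq C\leq K\cdot{\rm Id}$, by Parseval's identity. By~\eqref{cov}, $C$ is also the conditional expectation of $\Phi\Phi^*$ given $X$. Hence
$$\int\|P_x\Phi\|^2\,d\rho=\int{\rm tr}(P_xC)\,d\mu\leq K\vep H.$$
Now
$$\sum_{h\leq H}(\phi\ot F')\circ(\tau\times S)^h=\langle\vec F'_H,P_x\Phi\rangle+\langle\vec F'_H-P_x\vec F'_H,\Phi\rangle.$$
Divide by $H$, condition on $\ci$ and apply the Cauchy--Schwarz inequality. This gives
$$\|\E_\rho(\phi\ot F'\mid\ci)\|_1\leq\sqrt{K\vep}\,\|F'\|_2+\sqrt\vep\,\|\phi\|_2,$$
and~\eqref{ac} follows.

{\em Step 3.} By Theorem D, we can write $\pi_0=\phi+\sum_\theta\phi_\theta$ in $\cz$. Here $\sigma_\phi$ is absolutely continuous, $\theta$ runs over the rational points of $\T$, and $\phi_\theta\circ\tau=e(\theta)\phi_\theta$. By Step 2, $\phi$ contributes nothing to $\E_\rho(\pi_0\ot F\mid\ci)$.

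For $\bfu=\mob$, all $\phi_\theta$ vanish by~\eqref{mrt}, which proves (i). In case (ii), the $H$th ergodic average of $\phi_\theta\ot F$ is $\phi_\theta\ot\frac1H\sum_{h\leq H}e(h\theta)F\circ S^h$. It tends to zero in $L^1(\rho)$ because $\sigma_F(\{-\theta\})=0$. \qed

\section{Applications: Rokhlin extensions and circle fibres}
\subsection{Rokhlin extensions}
Let $(X,\mu,T)$ be admissible and let $G$ be an lcsc group. For a Borel cocycle $\va\colon X\to G$ and a continuous action $\cs=(S_t)_{t\in G}$ on a compact metric space $Y$, put $\tfs(x,y)=(Tx,S_{\va(x)}y)$. Every $\tfs$-invariant probability measure projects onto $\mu$.

\begin{Prop}\label{p:rank}
If $\va$ is recurrent, then $\tfs$, with any invariant probability measure, is an extension of $T$ of sublinear rank.
\end{Prop}
\begin{proof}
It suffices to treat $F=f\ot g$ with $f,g$ continuous and $|f|\leq1$. Fix $\vep>0$ and $J\geq1/\vep$. Choose a neighbourhood $U$ of the identity with $\|g\circ S_t-g\|_\infty<\vep$ for $t\in U$. Let $X_K$ be the set of $x$ such that $\va^{(n)}(x)\in U$ for at least $J$ values $n\in[1,K]$. By~\eqref{returns}, we can fix $K$ with $\mu(X_K)>1-\vep$. Let $H\geq K/\vep$.

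Given $x$, put $g_h=g\circ S_{\va^{(h)}(x)}$. Choose greedily a maximal set $E_x\subset\{1,\ldots,H\}$ such that the functions $g_h$, $h\in E_x$, are at uniform distance at least $2\vep$ from each other. Attach each $h\leq H$ to the first $h'\in E_x$ with $\|g_h-g_{h'}\|_\infty<2\vep$. This partitions $\{1,\ldots,H\}$ into $|E_x|$ classes, measurably in $x$. Let $P_x$ project onto the span of the vectors $(f(T^hx)\raz_C(h))_{h\leq H}$, where $C$ runs over the classes. Then for all $y$,
$$\|\vec F_H(x,y)-P_x\vec F_H(x,y)\|^2\leq4\vep^2H.$$

Let $h\in E_x$, $h\leq H-K$ and $T^hx\in X_K$. Since $\va^{(h+n)}(x)=\va^{(n)}(T^hx)\va^{(h)}(x)$, there are at least $J$ indices $h'\leq H$ with $\|g_{h'}-g_h\|_\infty<\vep$. These sets of indices are disjoint for different $h\in E_x$. Hence
$${\rm rank}\,P_x\leq|E_x|\leq H/J+K+\#\{h\leq H:T^hx\notin X_K\},$$
and the integral of the right side is at most $3\vep H$.
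\end{proof}

\begin{Th}\label{t:rokhlin}
Let $(X,\mu,T)$ be admissible, $G$ an lcsc group and $\va\colon X\to G$ continuous. Then $\tfs$ is M\"obius disjoint for every continuous $G$-action $\cs$ on a compact metric space if and only if $\va$ is recurrent. In this case:
\begin{enumerate}[(i)]
\item each $F\in C(X\times Y)$ is strongly orthogonal to $\mob$;
\item if $\tfs$ is uniquely ergodic and totally ergodic, then each zero mean $F\in C(X\times Y)$ is strongly orthogonal to every $\bfu\in\cm$.
\end{enumerate}
\end{Th}
\begin{proof}
For recurrent $\va$, apply Proposition~\ref{p:rank} and Theorem~\ref{t:crit}. In a totally ergodic system, the spectral measure of a zero mean function has no rational atoms, so (ii) follows as well as (i).

Suppose that $\va$ is not recurrent. Then there are a set $C$ of positive measure and a symmetric neighbourhood $U$ of the identity with the following property. For a.e.\ $x$, the elements $t_n=\va^{(n)}(x)$ satisfy $t_nt_m^{-1}\notin U$ whenever $n\neq m$ and $T^nx,T^mx\in C$.

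Choose $f\in C(X)$ with $\|f-\raz_C\|_{L^1(\mu)}<\mu(C)/4$. The squarefree numbers have density $6/\pi^2>1/2$. So by Fatou's lemma and the ergodic theorem we can fix $x$ as above with
\begin{gather*}
\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\mob(n)^2\raz_C(T^nx)>\frac{\mu(C)}2,\\
\lim_{N\to\infty}\frac1N\sum_{n\leq N}|f-\raz_C|(T^nx)<\frac{\mu(C)}4.
\end{gather*}

Take a continuous $\psi\colon G\to[0,1]$, equal to $1$ at the identity and supported in a compact set $V$ with $V^{-1}V\subset U$. Put
$$\Psi(t)=\sum_{n\geq1,\ T^nx\in C}\mob(n)\psi(tt_n^{-1}).$$
The summands have disjoint supports. So $|\Psi|\leq1$, and $\Psi(t_n)=\mob(n)$ whenever $T^nx\in C$. Also $\sup_t|\Psi(st)-\Psi(t)|\to0$ as $s$ tends to the identity.

By the Arzel\`a--Ascoli theorem, the right translates of $\Psi$ have compact closure $Y$ for locally uniform convergence. The group acts continuously on $Y$ by $(S_ty)(s)=y(st)$. If $g\in C(Y)$ is evaluation at the identity, then $g(S_t\Psi)=\Psi(t)$. Therefore
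$$\limsup_{N\to\infty}\Big|\frac1N\sum_{n\leq N}(f\ot g)\big(\tfs^n(x,\Psi)\big)\mob(n)\Big|\geq\frac{\mu(C)}4,$$
and $\tfs$ is not M\"obius disjoint.
\end{proof}

Theorem A follows from Theorem~\ref{t:rokhlin}, Lemma~\ref{l:adm} and Atkinson's theorem.

\begin{Remark}
Total ergodicity is necessary in (ii). Without it, an ergodic system factors onto the rotation on $\Z/q\Z$ for some prime $q$. This rotation is the Furstenberg system of the multiplicative function $\raz_{q\nmid n}$, so condition (c) of Lemma~\ref{l:equiv} fails for some zero mean $F$.
\end{Remark}

\begin{Cor}\label{c:models}
Let $(X,\mu,T)$ be admissible and let $\va\colon X\to G$ be a measurable recurrent cocycle. Let $\cs$ be a measure-preserving $G$-action on a standard probability space $(Y,\nu)$ such that $(X\times Y,\mu\ot\nu,\tfs)$ is ergodic. Then conclusion (i) of Theorem~\ref{t:rokhlin} holds in every uniquely ergodic model of $\tfs$. If $\tfs$ is totally ergodic, so does conclusion (ii).
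\end{Cor}
\begin{proof}
By \cite{Var}, $\cs$ is isomorphic to a continuous action on a compact metric space with an invariant measure. Sublinear rank is a measure-theoretic property, so Proposition~\ref{p:rank} and Theorem~\ref{t:crit} apply.
\end{proof}

\begin{Remark}
The convergence~\eqref{ran} holds, for every irrational $\alpha$ and every continuous flow, also when $\va$ is only Riemann integrable with zero mean. Indeed, let $\widehat X$ be the closure of $\{(x,(\va(T^nx))_{n\in\Z}):x\in\T\}$ in $\T\times\R^\Z$, with the map $T\times{\rm shift}$. The projection onto $\T$ is one-to-one over each point whose orbit avoids the discontinuities of $\va$. So $\widehat X$ is a uniquely ergodic model of $T$ on which $\va$ becomes continuous, and Proposition~\ref{p:rank} and Theorem~\ref{t:crit} apply to the extension of $\widehat X$. This covers the affine cocycle $\{x\}-\frac12$, which was studied in \cite{KL} for $\alpha$ with bounded partial quotients.
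\end{Remark}

\subsection{Extensions by circle homeomorphisms}\label{s:circle}
Theorem B is the case $X=\T$ of the following result.

\begin{Th}
Let $(X,\mu,T)$ be admissible and let $S(x,y)=(Tx,f_x(y))$ be a homeomorphism of $X\times\T$. Then each $F\in C(X\times\T)$ is strongly orthogonal to $\mob$.
\end{Th}
\begin{proof}
By Theorem~\ref{t:crit}, it suffices to show that $F=f\ot g$ has sublinear rank over $X$ for each invariant measure, where $f\in C(X)$, $g\in C^1(\T)$ and $|f|,|g|\leq1$.

Fix $\vep>0$, $H$ and $x$. Composition with a homeomorphism of the circle preserves the total variation ${\rm Var}(g)$. So the curve $y\mapsto\vec F_H(x,y)$ has $\ell^1$-length at most $H\,{\rm Var}(g)$. We can therefore choose at most $1+{\rm Var}(g)/\vep$ points on the curve such that each of its points is within $\ell^1$-distance $\vep H$ of one of them. The corresponding coordinates of two points differ by at most $2$, so the squared Euclidean distance is at most $2\vep H$.

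Let $P_x$ project onto the span of the chosen points. By uniform continuity, the same projection gives squared error at most $3\vep H$ on all fibres near $x$. By compactness, we obtain a Borel family of projections, taking finitely many values, with this error on every fibre. Their ranks are at most $1+{\rm Var}(g)/\vep$, which is less than $\vep H$ for large $H$.
\end{proof}

\end{document}
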